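# Finiteness length of solvable arithmetic groups over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf T\ltimes\mathbf U$ be a split solvable group over a global function field of characteristic $p$, and assume that some cocharacter of $\mathbf T$ contracts $\mathbf U$. We determine the finiteness length of every group between $\mathbf U(\mathcal O_S)$ and $(\mathbf T\ltimes \mathbf U)(\mathcal O_S)$. It is governed by a convexity condition on the weights of the mod $p$ homology of $\mathbf U$. There is no restriction on $p$ or on the constant field.

&nbsp;

The first computations of finiteness lengths for higher rank $S$-arithmetic groups over function fields, due to Abels and Abramenko, needed a large constant field. Schulz's theorem that hemisphere complexes are spherical [Schu] removed this obstacle. It is the local ingredient in the work of Bux and Wortman [BW] and in the Rank Theorem of Bux, Köhl and Witzel [BKW], which settles the reductive case.

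Much less is known in the presence of a unipotent radical. Bux [Bu1] and Kochloukova [Ko] treated metabelian groups. Bux [Bu2] showed that Borel subgroups of Chevalley groups have finiteness length $|S|-1$. He also obtained partial results on their $\Sigma$-invariants, which control the subgroups containing the unipotent radical. Over number fields, Abels [Ab] characterized finite presentability by the weights on the first two homology groups of a nilpotent Lie algebra (see also [CT]). Schesler [Sche] treated subgroups of Borel groups over $\mathbb Z[1/m]$, but only for classical types and large primes, because the links that arise are no longer hemisphere complexes. For a general solvable group there is not even a building on which it acts cocompactly.

We give a criterion in all dimensions. Let $k$ be a global function field of characteristic $p$ and $S$ a finite non-empty set of places. Let a $k$-split torus $\mathbf T$ act on a smooth connected unipotent $k$-group $\mathbf U$. Throughout we assume:

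> There is a cocharacter $\delta$ of $\mathbf T$ all of whose weights on $\operatorname{Lie}\mathbf U$ are positive.

Put $N=\mathbf U(\mathcal O_S)$, for the integral structure fixed in Section 1. Let $\Lambda$ be any subgroup of $\mathbf T(\mathcal O_S)$, and put $\Gamma=\Lambda\ltimes N$. Since $\Lambda$ need not be Zariski dense, this covers, up to commensurability, the $S$-arithmetic subgroups of every split solvable group whose unipotent radical has a positive grading commuting with the torus.

Let $X^*$ be the character lattice of $\mathbf T$. A *weight of degree $t\ge1$* is an element $\lambda\in X^*[1/p]$ for which there is a non-zero additive map
$$\phi:H_t(\mathbf U(k);\mathbb F_p)\longrightarrow\bar k\quad\text{with}\quad \phi(\tau x)=\lambda(\tau)\phi(x)\ \text{ for all }\tau\in\mathbf T(k).$$
Let $W_t$ be the set of these weights. For $v\in S$ we write $\lambda_v$ for the homomorphism $\tau\mapsto -v(\lambda(\tau))$. The convexity condition reads:

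**$(T_n)$** There is no relation $c_1(\lambda_1)_{v_1}+\dots+c_m(\lambda_m)_{v_m}=0$ on $\Lambda$ with $m\geq 1$, $c_i>0$, $v_i\in S$, $\lambda_i\in W_{t_i}$ and $t_1+\dots+t_m\le n$.

We prove:

**Theorem A.** *For $n\ge1$ the following are equivalent.*

- *a) $\Gamma$ is of type $F_n$.*
- *b) $\Gamma$ is of type $FP_n$.*
- *c) $H_t(N;\mathbb F_p)$ is a finitely generated $\mathbb F_p[\Lambda]$-module for all $t\le n$.*
- *d) Condition $(T_n)$ holds.*

Every weight of degree $t$ is a sum of at most $t$ weights of $\mathbf U$, each multiplied by a power of $p$. So for a vector group, $(T_n)$ is the $n$-tameness of Bieri and Groves [BG]. For $n=2$ it has the shape of Abels's conditions. For Borel groups it becomes completely explicit.

**Theorem B.** *Let $\mathbf B$ be a Borel subgroup of a Chevalley group, with unipotent radical $\mathbf U$, and let $\mathbf U(\mathcal O_S)\le\Gamma\le\mathbf B(\mathcal O_S)$. Then $\Gamma$ is of type $F_n$ if and only if no non-trivial non-negative combination of at most $n$ of the characters $\alpha_v$, with $\alpha$ a simple root and $v\in S$, vanishes on $\Gamma$.*

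For $\Gamma=\mathbf B(\mathcal O_S)$ the product formula gives back Bux's theorem. Non-split tori and unipotent groups without a positive grading are not treated here.

The proof does not analyze links. We let $\Gamma$ act on complexes modelled on Bruhat–Tits buildings and on Åberg's products of trees [Åb], and we cut these complexes into open convex polyhedra. This shows that a large subgroup of the torus acts unipotently on their homology. By the Mautner phenomenon, a large subgroup of $\mathbf U$ then acts trivially, which makes the homology accessible through group homology. The remaining ingredient is a product decomposition of the homology of $\mathbf U(k)$ over the embeddings of $k$. Separating homology by torus characters is an idea familiar from generic cohomology [CPSK]. The use of valuations in 2.9 goes back to [BG], and the use of amalgams in 4.6 to [Ab].

## 1 Notations, conventions and recalls

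### Unipotent groups

Tensor products are over $\mathbb F_p$. Homology of groups is that of abstract groups, with coefficients $\mathbb F_p$ unless stated otherwise. We write $\mathcal O_v\subset k$ for the uncompleted valuation ring of $v$, and we fix a uniformizer $\pi_v\in k$. An element $\gamma\in X^*[1/p]$ is *positive* if $\langle\gamma,\delta\rangle>0$. For positive $\gamma\in X^*$, let $k_\gamma$ be the additive group $k$ with $\mathbf T(k)$ acting through $\gamma$.

A smooth connected commutative affine $p$-torsion group on which a torus acts without non-trivial fixed points is a vector group with linear action [CGP, §B.4]. Hence $\mathbf U$ has a $\mathbf T$-stable central series with factors $\mathbb G_a$ of positive weights $\gamma_1,\gamma_2,\dots$. Each step has an equivariant section, because $\mathbf T$ is linearly reductive. We obtain coordinates $x_i$ of weight $\gamma_i$ in which
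$$(xy)_i=x_i+y_i+f_i(x_1,\dots,x_{i-1},y_1,\dots,y_{i-1}),$$
with $f_i$ homogeneous of weight $\gamma_i$. Inversion has the same triangular form.

We rescale the coordinates so that all coefficients lie in $\mathcal O_S$, and we let $N$ be the group of points with coordinates in $\mathcal O_S$. It is stable under $\mathbf T(\mathcal O_S)$ and under $\delta(x)$ for $0\ne x\in\mathcal O_S$.

An *axis* is the set of points with at most one prescribed coordinate non-zero. It need not be a subgroup. A subgroup that is a product set in these coordinates is generated by its points on the axes: divide off the first non-zero coordinate and repeat.

### Polyhedra

A finite family of linear forms on a real vector space is *balanced* if it satisfies a linear relation with all coefficients positive. The empty family is balanced.

**1.1 Lemma.** *Let $J$ be a finite family of linear forms with span $L$ of dimension $r$, and let $P=\{\beta<b_\beta\text{ for all }\beta\in J\}$ be non-empty. If $J$ is balanced, then $(\overline P,\partial P)\cong(D^r,S^{r-1})\times L^\perp$. Otherwise $\partial P$ is contractible. So $H_s(\overline P,\partial P)=0$ unless $J$ is balanced and $s=r$, and translations along $L^\perp$ act trivially on this group.*

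*Proof.* The set $\overline P$ is the product of $L^\perp$ and a convex polyhedron that contains no line. By linear duality the latter is bounded exactly if $J$ is balanced. If it is unbounded, it is homeomorphic to a half space. ∎

### Direct systems

Let $A$ be a free abelian group of finite rank. For $B\le A$ let $\mathfrak a_B\subset\mathbb Z[A]$ be the ideal generated by all $b-1$ with $b\in B$.

Let $\mathcal B$ be a finite set of subgroups of $A$. An $A$-module $M$ is *supported on $\mathcal B$* if every element is killed by a power of $\prod_{B\in\mathcal B}\mathfrak a_B$. This property passes to subquotients, extensions and direct limits. We write $M_{\mathcal B}$ for the largest submodule of $M$ supported on $\mathcal B$.

A direct system $(M_R)_{R\in\mathbb N}$ is *essentially supported on $\mathcal B$* if for every $R$ the image of $M_R$ in some later term is supported on $\mathcal B$. For $\mathcal B=\emptyset$ we say *essentially zero*. This property also passes to subquotients and extensions, hence through spectral sequences. It is shared by *interleaved* systems, that is, systems whose sufficiently long transition maps factor through each other.

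**1.2 Brown's criterion** [Br2, Theorems 2.2 and 3.2]. *Let a group act with finite stabilizers on a contractible complex that is an increasing union of cocompact subcomplexes $Y_R$. If $\widetilde H_j(Y_R;\mathbb Z)$ is essentially zero for all $j<n$, the group is of type $FP_n$. If the $Y_R$ are connected and every $\pi_1(Y_R)$ has trivial image in a later one, the group is finitely presented.*

## 2 Weights

### Polynomial modules

**2.1 Lemma.** *Let $d_1,\dots,d_s$ be positive integers and $v_1,\dots,v_s\in S$. Then $\mathcal O_{v_1}\otimes\dots\otimes\mathcal O_{v_s}$ is a noetherian module over the monoid $\prod_{v\in S}(\mathcal O_v\setminus 0)$, where $(x_v)$ acts as $x_{v_1}^{d_1}\otimes\dots\otimes x_{v_s}^{d_s}$. Likewise, for every field $\Omega$ of characteristic $p$, the ring $\Omega\otimes k^{\otimes s}$ is a noetherian $\Omega[k^\times]$-module.*

*Proof.* Write $\mathcal O_v$ as a localization of a finitely generated subring $R_v$. Put $R=\bigotimes_j R_{v_j}$, and let $R'$ be the subring generated by the operators with all $x_v\in R_v$.

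Let $x\in R_v$ be non-constant. For $v_j=v$, let $x_j\in R$ be $x$ placed in the $j$-th slot. Suppose that some $x_j$ is not integral over $R'$. Then $R$ maps to a valued field in which $R'$ is integral and $|x_j|>1$. Choose a non-constant $f\in\mathbb F_p[X]$ that does not vanish at the residue classes of those $x_i$ with $|x_i|\le1$. Then $\prod_{v_i=v}f(x_i)^{d_i}\in R'$ has absolute value greater than $1$, a contradiction.

So $R$ is finite over $R'$, and $R'$ is finitely generated by the Artin–Tate lemma. Inverting the operators given by units of the $\mathcal O_v$ turns $R$ into $\bigotimes\mathcal O_{v_j}$. For the second claim take all $v_j$ equal, invert all operators and extend scalars. ∎

From now on $\Omega$ is algebraically closed of characteristic $p$. Two embeddings $k\to\Omega$ are *equivalent* if they differ by a power of Frobenius. An embedding $\sigma$ and an element $\lambda\in X^*[1/p]$ give a character $\sigma\lambda:\mathbf T(k)\to\Omega^\times$.

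**2.2 Lemma.** *If $\sigma_1,\dots,\sigma_m$ are pairwise inequivalent and $\prod\sigma_i\lambda_i$ is trivial, then all $\lambda_i$ are zero.*

*Proof.* A proper closed subgroup of $\Omega^m$ is annihilated by a non-zero additive polynomial. The characters $\sigma_i^{p^e}$ of $k^\times$ are distinct, hence linearly independent. So the image of $(\sigma_i):k\to\Omega^m$ is Zariski dense, and no non-trivial Laurent monomial is constant on it. Now restrict to cocharacters. ∎

**2.3 Lemma and definition.** *If $\gamma=p^e\gamma'$ with $\gamma'\in X^*\setminus pX^*$, then $k_\gamma$ is a direct sum of $p^e$ copies of the simple module $k_{\gamma'}$.* A group with an action of $\mathbf T(k)$ is *weighted* if it has a finite invariant central series with factors of the form $k_\gamma$. *Invariant subgroups of weighted groups, and quotients by invariant normal subgroups, are weighted.*

*Proof.* The image of $\gamma'$ contains all $d$-th powers for some $d$ prime to $p$. These span a subfield over which $k$ is separable algebraic. An embedding $\sigma:k\to\bar k$ over this subfield satisfies $\sigma(x)^d=x^d$. By 2.2 it is equivalent to the inclusion, hence equal to it. So the subfield is $k$, and $k_{\gamma'}$ is simple. The rest follows from $[k:k^{p^e}]=p^e$. ∎

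The *polynomial modules* form the smallest class of $\mathbb F_p[\mathbf T(k)]$-modules that contains all $k_{\gamma_1}\otimes\dots\otimes k_{\gamma_s}$, $s\geq 0$, and is closed under subquotients and extensions. It is closed under tensor products.

The homology of an elementary abelian $p$-group $Z$ is naturally the tensor product of its exterior and divided power algebras if $p$ is odd, and the divided power algebra if $p=2$ (see [Br1, V.6]). By the Hochschild–Serre spectral sequence, the homology groups of a weighted group are therefore polynomial.

For polynomial $V$, let $V^\vee\subset\operatorname{Hom}(V,\Omega)$ be the sum of the generalized eigenspaces of $\mathbf T(k)$.

**2.4 Lemma.** *The functor $V\mapsto V^\vee$ is exact, and $(V\otimes V')^\vee=V^\vee\otimes_\Omega V'^\vee$. The characters occurring in $k_\gamma^\vee$ are the $\sigma\gamma$.*

*Proof.* By 2.1 the module $\Omega\otimes V$ is noetherian, so exactness follows from the Artin–Rees lemma.

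Let $V=k_{\gamma_1}\otimes\dots\otimes k_{\gamma_s}$. By 2.1, $V^\vee$ consists of the functionals on the algebra $\Omega\otimes V$ that vanish on an ideal of finite codimension. This gives the last claim, and it gives the tensor formula for such modules.

The natural map $V^\vee\otimes_\Omega V'^\vee\to(V\otimes V')^\vee$ is always injective. By exactness, its surjectivity passes to submodules, quotients and extensions in each variable. ∎

So every character in $V^\vee$ has the form $\prod\sigma_i\lambda_i$ with inequivalent $\sigma_i$ and positive $\lambda_i$. By 2.2 its factors are unique. Let $V^\vee_\sigma$ be the part of $V^\vee$ on which the characters have the form $\sigma\lambda$, with $\lambda=0$ allowed, and let $W(V)$ be the set of these $\lambda$.

We have $\lambda\in W(V)$ exactly if $V\otimes_{\mathbb F_p[\mathbf T(k)]}\bar k\neq0$, where $\mathbf T(k)$ acts on $\bar k$ through $\lambda$. So $W(V)$ depends neither on $\sigma$ nor on $\Omega$. Positive weights cannot cancel, and therefore
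$$(V\otimes V')^\vee_\sigma=V^\vee_\sigma\otimes_\Omega V'^\vee_\sigma,\qquad W(V\otimes V')=W(V)+W(V').$$
For a weighted group $H$ we put $W_t(H)=W(H_t(H))$. Thus $W_t=W_t(\mathbf U(k))$. We have $W_0(H)=\{0\}$, and $W_t(H)$ consists of positive elements for $t\ge1$.

### The product decomposition

**2.5 Proposition.** *For a weighted group $H$, the cup product gives an isomorphism*
$$\bigotimes_{\sigma}H_*(H)^\vee_\sigma\longrightarrow H_*(H)^\vee ,$$
*where $\sigma$ runs through the equivalence classes of embeddings and almost all tensor factors are $1$.*

*Proof.* Let $H=k_\gamma$. Divided powers are the invariants in tensor powers, and exterior powers are the images of the antisymmetrizers. By 2.4, the algebra $H_*(H)^\vee$ is therefore the tensor product of an exterior and a symmetric algebra on $H^\vee$ if $p$ is odd, and a symmetric algebra on $H^\vee$ if $p=2$. Since $H^\vee=\bigoplus_\sigma H^\vee_\sigma$, the claim holds.

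In general let $Z\cong k_\gamma$ be the last term of the central series, and apply $(\;)^\vee$ to the Hochschild–Serre spectral sequence. By 2.4 we get a spectral sequence of algebras that converges to $H_*(H)^\vee$ and has
$$E_2=H_*(H/Z)^\vee\otimes_\Omega H_*(Z)^\vee .$$
Its $\sigma$-parts are spectral sequences as well, and multiplication maps their tensor product to it. By induction this map is an isomorphism on $E_2$. Hence it is one on the abutment. ∎

**2.6 Corollary.** *A character $\chi:\mathbf T(k)\to\Omega^\times$ has a non-zero eigenfunctional on $H_t(H)$ if and only if $\chi=\prod\sigma_i\lambda_i$ with inequivalent $\sigma_i$, with $\lambda_i\in W_{t_i}(H)$, $t_i\ge1$ and $\sum t_i=t$.*

### Normal subgroups

Let $H$ be weighted, let $I$ be an invariant normal subgroup, and put $\bar H=H/I$. Let $C$ be the set of finite sums of elements of $W_1(\bar H)$, including the empty sum. Note that $W_1(\bar H)\subset W_1(H)$.

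The group $H$ acts nilpotently on $H_t(I)$. Indeed, it acts trivially on the $E^2$-terms obtained from a central series of $H$ intersected with $I$.

**2.7 Lemma.** *If $k_\gamma$ is a factor of $\bar H$, then $\gamma\in C$. Moreover $W_s(\bar H)\subset C$ for all $s$.*

*Proof.* The lower central series of $\bar H$ can be refined so that its factors are quotients of tensor powers of $H_1(\bar H)$. Hence $W(k_\gamma)\subset C$ for every factor. The module $H_s(\bar H)$ is built from tensor products of factors. ∎

**2.8 Lemma.** *$W_t(I)\subset\bigcup_{t'\le t}\,(W_{t'}(H)+C)$.*

*Proof.* We use induction on $t$, the case $t=0$ being clear. Put $V=H_t(I)$, and let $\mathfrak m$ be the augmentation ideal of $\bar H$. The filtration $\mathfrak m^iV$ is finite, and its factors are quotients of $H_1(\bar H)^{\otimes i}\otimes V/\mathfrak mV$. Hence $W(V)\subset W(V/\mathfrak mV)+C$.

Now $V/\mathfrak mV$ is the term $E^2_{0,t}$ of the Hochschild–Serre spectral sequence. So a weight of it lies in $W_t(H)$ or is a weight of $H_s(\bar H;H_{t-s+1}(I))$ for some $s\ge2$. In the second case, filtering the coefficients shows that it lies in $W_s(\bar H)+W_{t-s+1}(I)$. Apply 2.7 and the induction hypothesis. ∎

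### Necessity of the criterion

**2.9 Proposition.** *In Theorem A, c) implies d).*

*Proof.* Suppose there is a relation $\sum c_i(\lambda_i)_{v_i}=0$ with $t=\sum t_i\le n$. We may take the $c_i$ rational. Let $\Omega$ be the completed algebraic closure of $\mathbb F_p((X))$, with valuation $w$.

The completion of $k$ at $v_i$ is a field of Laurent series in $\pi_{v_i}$. Sending $\pi_{v_i}$ to any element of valuation $c_i$ gives an embedding $\sigma_i$ with $w\circ\sigma_i=c_iv_i$. There are uncountably many choices, so we can make the $\sigma_i$ pairwise inequivalent. By 2.6 the character $\chi=\prod\sigma_i\lambda_i$ has a non-zero eigenfunctional $\phi$ on $H_t(\mathbf U(k))$. The relation says that $w\circ\chi$ vanishes on $\Lambda$.

The group $\mathbf U(k)$ is the directed union of the groups $\delta(x)^{-1}N$ with $0\ne x\in\mathcal O_S$. So the subgroup $Y=\phi(H_t(N))$ of $\Omega$ is not zero. By c) it is a finitely generated module over $\mathbb F_p[\chi(\Lambda)]$, hence bounded. But it is stable under multiplication by $\chi(\delta(x))$, and this element has negative valuation if $x$ has poles at all places of $S$. This is a contradiction. ∎

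## 3 Complexes of cosets

### Lattices

We separate the places by putting $U=\mathbf U(k)^S$ and $\mathbb T=\mathbf T(k)^S$. The factor with index $v$ carries the $v$-adic topology. Let $k_{v,\gamma}$ be $k_\gamma$ with $\mathbb T$ acting through its $v$-th factor.

Let $\mathbb T^+$ be the monoid generated by $\mathbb T^0=\prod_v\mathbf T(\mathcal O_v)$ and $\prod_v\delta(\mathcal O_v\setminus0)$. It contains $z=(\delta(\pi_v))_v$.

Let $H$ be a group, or a module, with an action of $\mathbb T$. A *lattice* in $H$ is a $\mathbb T^+$-invariant subgroup $H_0$ that satisfies the ascending chain condition on $\mathbb T^+$-invariant subgroups and has $\bigcup_Rz^{-R}H_0=H$. We will use the following facts.

- A lattice induces lattices in invariant subgroups and in quotients.
- For any two lattices, $H_0\subset z^{-R}H_1$ for large $R$, by the chain condition.
- Tensor products of fractional ideals are lattices in tensor products of modules $k_{v,\gamma}$, by 2.1.

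Every $\tau\in\Lambda$ determines cocharacters $a_v$ by $\langle\gamma,a_v\rangle=\gamma_v(\tau)$. This maps $\Lambda$, with finite kernel, onto a free abelian group $A$. We embed $A$ in $\mathbb T$ by $a\mapsto(a_v(\pi_v^{-1}))_v$. Then the diagonal copy of $\Lambda$ lies in $A\mathbb T^0$.

We regard the $\gamma_v$ as linear forms on $E=A\otimes\mathbb R$ and call $\gamma_v$ the *form* of $k_{v,\gamma}$. An element $a\in A$ acts on $k_{v,\gamma}$ as $\pi_v^{-\gamma_v(a)}$. For a rational subspace $L\subset E^*$ we put $A_L=A\cap L^\perp$.

Cut $E$ into open cells by the integer level sets of a finite spanning set of integral forms. We tacitly enlarge this set so that it contains the finitely many forms used below. This merely subdivides our complexes.

**3.1 Definition.** A *family* in $H$ assigns to each cell $c$ a lattice $K_c$, such that $K_{c+a}=aK_c$ for $a\in A$, and $K_c\subset K_{c'}$ whenever $c'$ is a face of $c$. Suppose $H$ has a given central series with factors $k_{v,\gamma}$. A family is *standard* if on each factor it induces $\pi_v^{-\lfloor\gamma_v(c)\rfloor-r}\mathcal O_v$, for an integer $r$ depending only on the factor.

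Any two families satisfy $K\subset z^{-R}K'$ for large $R$, because $A$ has finitely many orbits of cells. A module with a lattice $V_0$ has a family: let $V_c$ be the sum of the $aV_0$ for which $c$ lies in a fixed large ball about $a$.

In $U$ we have the *boxes*, defined by the conditions
$$v(x_{i,v})\ge-\lfloor(\gamma_i)_v(c)\rfloor-r_i .$$
They are subgroups if the $r_i$ grow fast enough, since the group law is triangular and homogeneous and $\lfloor s\rfloor+\lfloor s'\rfloor\le\lfloor s+s'\rfloor$. Boxes are standard families.

Let $\bar U$ be a quotient of $U$ by an invariant normal subgroup. By 2.3, the image of the coordinate series refines to a central series of $\bar U$ with factors $Z_i$ of the form $k_{v,\gamma}$. The axes provide $\mathbb T$-equivariant set-theoretic sections $s_i:Z_i\to\bar U$ with $s_i(0)=1$.

**3.2 Lemma.** *There is a family in $U$ whose image in $\bar U$ is standard.*

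*Proof.* First we find a standard family in $\bar U$. Let $Z$ be the last factor. By induction there is a standard family $K''$ in $\bar U/Z$. Take a family in $\bar U$ whose image contains $K''$, and intersect it with the preimage of $K''$. Then multiply it by a standard family of the central subgroup $Z$ that contains its intersection with $Z$. The result is standard.

Finally, intersect the preimage of this family in $U$ with a large box. ∎

### The complexes

For a family $K$ in $U$ or in $\bar U$, let $X_K$ be the complex obtained by gluing copies $uE$ of $E$ as follows: the cells $uc$ and $u'c$ are identified if $u^{-1}u'\in K_c$. The group $A\mathbb T^0\ltimes U$ acts on $X_K$, with $A$ translating $E$ and $\mathbb T^0$ fixing $E$.

We study the direct system $X_R=X_{z^{-R}K}$. Different families give interleaved systems, so we may choose $K$ as we please.

**3.3 Observation.** *For $K$ in $U$, Brown's criterion applies to the action of $\Gamma$ on the mapping telescope of the $X_R$.*

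Indeed, every finite subcomplex of $X_R$ is eventually mapped into $E$, so the telescope is contractible. Stabilizers are finite because $\mathcal O_S$ is discrete in $k^S$. The action on $X_R$ is cocompact because $\mathcal O_S$ has finitely many orbits on $k^S$ modulo any product of fractional ideals.

**3.4 Proposition.** *Let $K$ be a standard family in $\bar U$. Then $X_K$ is the union of a well-ordered chain of $A$-invariant subcomplexes that starts with $E$. Each later one arises from the union of its predecessors by attaching polyhedra $u\overline{P_u}\subset uE$ along their boundaries. Here*
$$P_u=\{\alpha<b_\alpha(u)\text{ for all }\alpha\in J\},$$
*where $J$ is a non-empty subfamily of the forms of $\bar U$ that depends only on the step. If $L$ is the span of $J$, then $A_L$ fixes these elements $u$.*

*Proof.* Let $F_v\subset\mathcal O_v$ be an additive complement of the maximal ideal. The finite expansions $\sum_jd_j\pi_v^{-j}$ with digits $d_j\in F_v$ form an $A$-invariant subset of each factor $Z_i=k_{v,\gamma}$. Those with $d_j=0$ for $j\le\lfloor\gamma_v(c)\rfloor+r$ represent $Z_i$ modulo the lattice induced by $K_c$. A given non-zero expansion is such a representative exactly for the cells in an open half space $\{\gamma_v<b\}$. If $\gamma_v=0$, this set is $E$ or empty.

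Going down the central series, we see that each coset of $K_c$ contains exactly one element $u=s_1(x_1)s_2(x_2)\cdots$ in which all $x_i$ are representatives for $c$. So $X_K$ is the disjoint union of the sets $uP_u$, where $P_u$ is the intersection of the half spaces belonging to the non-zero $x_i$.

Let $\nu(u)$ be the tuple that counts the non-zero digits of $x_1,x_2,\dots$. These tuples are $A$-invariant, and they are well-ordered lexicographically. Let $c$ be a cell of $\partial P_u$, and let $i$ be the first index for which $x_i$ is not a representative for $c$. The normal form of $uK_c$ has the same $x_1,\dots,x_{i-1}$, while $x_i$ loses a digit. So it has smaller $\nu$.

Filter $X_K$ by $\nu$. The family $J$ is determined by the non-zero entries of $\nu$. The group $A_L$ fixes the corresponding $x_i$, hence $u$. ∎

The same filtration applies to chains with coefficients in a system pulled back from $E$. Together with 1.1 it gives:

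**3.5 Corollary.** *For standard $K$, the module $H_j(X_K;\mathbb Z)$ is supported on a finite set of subgroups of corank $j$ that is independent of $K$. If no non-empty subfamily of the forms is balanced, then $X_K$ is contractible.*

### The Mautner phenomenon

For $B\le A$, let $I_B\le U$ be the subgroup generated by the axes whose forms do not vanish on $B$. It is $\mathbb T$-invariant, and it is the product of its components $I_v\le\mathbf U(k)$.

**3.6 Lemma.**

- *a) $I_B$ is normal in $U$, and $B$ acts trivially on $U/I_B$.*
- *b) Let $M$ be an $A\ltimes U$-module in which every element is fixed by a lattice of $U$. Then $I_B$ fixes $M_{\{B\}}$, and $M_{\mathcal B}$ is $U$-invariant for every finite set $\mathcal B$.*

*Proof.* a) Choose $a\in B$ on which none of the forms in question vanishes. The elements contracted by $a$, and those contracted by $a^{-1}$, form subgroups $U^-$ and $U^+$. These are product sets, so they generate $I_B$. The remaining axes are fixed by $B$, and hence they normalize $U^\pm$.

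b) If $x\in M_{\{B\}}$, then $\mathbb Z[B]x$ is a finitely generated abelian group. So it is fixed pointwise by a lattice, and by all $B$-translates of that lattice. These translates cover the axes that generate $I_B$.

By a), the action of $B$ on the invariants $M^{I_B}$ commutes with that of $U$. Hence $M_{\{B\}}$ is $U$-invariant. The general case follows by induction, since
$$M_{\mathcal B\cup\{B\}}/M_{\mathcal B}=(M/M_{\mathcal B})_{\{B\}}. \qquad ∎$$

Cell stabilizers in $U$ are open, so b) applies to the homology of $X_R$ and to its subquotients.

## 4 Proof of Theorem A

Throughout this section we assume $(T_n)$.

### Coinvariants

Fix a subgroup $B\le A$ of corank less than $n$. Let $L\subset E^*$ be its annihilator, and put $I=I_B$ and $\bar U=U/I=\prod_v\bar U_v$. By 3.2 we choose $K$ with standard image in $\bar U$. Then $\bar X_R=X_R/I$ is a complex to which 3.4 applies.

The *generating forms* are the $\beta_v$ with $\beta\in W_1(\bar U_v)$. They lie in $L$ by 3.6 a), and they come from weights of degree one of $\mathbf U$. By 2.7, every form of $\bar U$ is a non-empty sum of generating forms.

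**4.1 Lemma.** *The complexes $\bar X_R$ are contractible.*

*Proof.* Otherwise, by 3.5, zero lies in the convex hull of the generating forms. By Carathéodory's theorem it lies in the convex hull of at most $\dim L+1\le n$ of them. This contradicts $(T_n)$. ∎

Call a direct system *small* if it is essentially supported on a finite set of subgroups $B'$ with $\operatorname{rk}(B+B')>\operatorname{rk}B$. Smallness passes to subquotients and extensions.

For a $\mathbb T$-module $V$ with a family $(V_c)$, let $h_s(V)$ be the direct system
$$H_s(\bar X_R;\,V/z^{-R}V_c),$$
with coefficients pulled back from $E$. Up to interleaving it does not depend on the family. A short exact sequence of modules, with the induced families, gives a long exact sequence.

**4.2 Lemma.** *Let $m\ge1$ and $\lambda_i\in W_{t_i}(I_{v_i})\cap X^*$ with $t_i\ge1$. Put $D=k_{v_1,\lambda_1}\otimes\dots\otimes k_{v_m,\lambda_m}$. If $s+\sum t_i\le n$, then $h_s(D)$ is small.*

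*Proof.* Write $\ell_i=(\lambda_i)_{v_i}$. We use the family $D_c=\bigotimes_i O_{i,c}$, where the $O_{i,c}$ are standard families of fractional ideals. The tensor product of the complexes $k\to k/O_{i,c}$ gives an exact sequence
$$0\to D/D_c\to\bigoplus_{|F|=1}D_F\to\bigoplus_{|F|=2}D_F\to\cdots,\qquad D_F=\bigotimes_{i\in F}k/O_{i,c}\otimes\bigotimes_{i\notin F}k ,$$
where $F\subset\{1,\dots,m\}$. So it suffices to consider $H_{s+|F|-1}(\bar X_R;D_F)$ for $F\ne\emptyset$.

By digit expansion, the coefficient system $k/O_{i,c}$ is a direct sum of constant systems on open half spaces $\{\ell_i<b\}$. So 3.4 filters the chain complex by direct sums of relative chain complexes of open polyhedra, tensored with $\bigotimes_{i\notin F}k$. The polyhedra are defined by $J\cup\{\ell_i:i\in F\}$, where $J$ is a family of forms of $\bar U$.

By 1.1 a piece contributes only if this family is balanced and spans a space of dimension $s+|F|-1$. Let $L'$ be the span of $J$ and all the $\ell_i$. Then
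$$\dim L'\le s+m-1,$$
and $A_{L'}$ acts trivially on the homology of the piece. There are finitely many possible $L'$. So it remains to show that $L\subset L'$ cannot happen.

Assume $L\subset L'$. By 2.8 we can write $\lambda_i=\mu_i+\eta_i$, where $\mu_i$ is zero or a weight of $\mathbf U$ of degree at most $t_i$, and $\eta_i$ is a sum of elements of $W_1(\bar U_{v_i})$. They are not both zero.

Substitute this into the balancing relation, and express the members of $J$ by generating forms. We find that zero lies in the convex hull of some generating forms and of the forms $(\mu_i)_{v_i}$ with $\mu_i\neq0$. All of these lie in $L'$. By Carathéodory's theorem, at most $\dim L'+1\le s+m$ of them suffice. Their total degree is at most
$$(s+m)+\sum_{i=1}^m(t_i-1)=s+\sum_{i=1}^m t_i\le n .$$
This contradicts $(T_n)$. ∎

The group $I_c=I\cap K_c$ has a central series whose factors are lattices in modules $k_{v,\gamma}$. By 2.1, each $H_t(I_c)$ is therefore a noetherian $\mathbb T^+$-module. Since $I=\bigcup_R z^{-R}I_c$, the module $H_t(I)$ arises from $H_t(I_c)$ by inverting $z$. This has two consequences.

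- The images of the $H_t(I_c)$ form a family in $H_t(I)$.
- The kernel of $H_t(I_c)\to H_t(I)$ dies in $H_t(z^{-R}I_c)$ for large $R$.

**4.3 Lemma.** *Let $t\ge1$, and let $V$ be a subquotient of the $\mathbb T$-module $H_t(I)$. Then $h_s(V)$ is small for all $s\le n-t$.*

*Proof.* Call a module *good* if $h_s$ is small for all $s\le n-t$. Goodness passes to direct summands and extensions.

Let $\mathcal R$ be the image of $\mathbb F_p[\mathbb T]$ in $\operatorname{End}H_t(I)$. It embeds in a finite power of $H_t(I)$. So it is noetherian, and its finitely generated modules have lattices. We show that all these modules are good. By prime filtrations and noetherian induction, it suffices to treat $\mathcal R/\mathfrak p$ for a prime $\mathfrak p$, assuming that all finitely generated torsion $\mathcal R/\mathfrak p$-modules are good.

Let $\Omega$ be an algebraic closure of the fraction field of $\mathcal R/\mathfrak p$, and let $\chi:\mathbb T\to\Omega^\times$ be the tautological character. By Nakayama's lemma, $\chi$ has a non-zero eigenfunctional on $H_t(I)$. By the Künneth formula for $I=\prod I_v$ and by 2.6,
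$$\chi(\tau)=\prod_i\sigma_i\lambda_i(\tau_{v_i})\quad\text{with }\lambda_i\in W_{t_i}(I_{v_i}),\ t_i\ge1,\ \sum t_i=t .$$
After twisting the $\sigma_i$ by Frobenius, we may assume $\lambda_i\in X^*$. Then $\chi$ factors through a homomorphism from the ring $D$ of 4.2 to $\Omega$. Let $D'$ be its image.

The module $D$ is good by 4.2. The module $D'$ has a resolution by finitely generated free $D$-modules, so it is good by dimension shifting. By 2.1 it is a non-zero finitely generated torsion-free $\mathcal R/\mathfrak p$-module. Hence it embeds in some $(\mathcal R/\mathfrak p)^e$, $e\geq 1$, with torsion cokernel. So $(\mathcal R/\mathfrak p)^e$ is good, and so is $\mathcal R/\mathfrak p$. ∎

Let $\widetilde C_R$ be the augmented integral chain complex of $X_R$.

**4.4 Proposition.** *For $j<n$, the system of hyperhomology groups $H_j(I;\widetilde C_R)$ is small.*

*Proof.* By 4.1, the complex $\widetilde C_R$ is quasi-isomorphic to the kernel of $C_*(X_R)\to C_*(\bar X_R)$. In degree $s$ this kernel is the sum, over the $s$-cells $x$ of $\bar X_R$, of the kernels of $\mathbb Z[I/I_x]\to\mathbb Z$. Here $I_x$ is the stabilizer of a lift of $x$. With coefficients in $\mathbb Z$ or $\mathbb F_p$, we obtain a spectral sequence
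$$E^1_{s,t}=\bigoplus_xH_t(I,I_x)\ \Longrightarrow\ H_{s+t-1}(I;\widetilde C_R),$$
in which only $t\ge1$ occurs.

The groups $I$ and $I_x$ have central series of bounded length with elementary abelian factors. So the integral $E^1$-terms, and hence $H_j(I;\widetilde C_R)$, are killed by a power of $p$ that does not depend on $R$. The quotient of $H_j(I;\widetilde C_R)$ by $p$ embeds in $H_j(I;\widetilde C_R\otimes_{\mathbb Z}\mathbb F_p)$. It therefore suffices to work with coefficients $\mathbb F_p$.

Put $V=H_t(I)$, and let $V_x$ be the image of $H_t(I_x)$. There is an exact sequence of coefficient systems
$$0\to V/V_x\to H_t(I,I_x)\to\ker\bigl(H_{t-1}(I_x)\to H_{t-1}(I)\bigr)\to0 .$$
The right-hand system is essentially zero, uniformly in $x$, because there are finitely many orbits of cells.

Since $U$ acts nilpotently on $V$, there is a finite filtration of $V$ by $\mathbb T\ltimes U$-submodules such that $U$ acts trivially on the factors $V'$. It filters $V/V_x$ by systems pulled back from $E$, whose homology is $h_s(V')$. These are small for $s+t=j+1\le n$ by 4.3. ∎

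### Acyclicity

**4.5 Proposition.** *The system $\widetilde H_j(X_R;\mathbb Z)$ is essentially zero for all $j<n$.*

*Proof.* We use induction on $j$. Put $M_R=\widetilde H_j(X_R;\mathbb Z)$. By 3.5, this system is essentially supported on a finite set $\mathcal B$ of subgroups of corank at most $j$. We show that any $B\in\mathcal B$ can be replaced by finitely many subgroups of larger rank, possibly by none. Since ranks are bounded, repeating this leads to $\mathcal B=\emptyset$.

Put $\mathcal B'=\mathcal B\setminus\{B\}$ and $I=I_B$. Consider the spectral sequence
$$H_s(I;\widetilde H_t(X_R;\mathbb Z))\Longrightarrow H_{s+t}(I;\widetilde C_R).$$
By the induction hypothesis, the map $H_0(I;M_R)\to H_j(I;\widetilde C_R)$ has essentially zero kernel. So by 4.4 the coinvariants $H_0(I;M_R)$ are essentially supported on a finite set $\mathcal B''$ of subgroups $B''$ with $\operatorname{rk}(B+B'')>\operatorname{rk}B$.

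By 3.6 b), the quotients $Q_R=M_R/(M_R)_{\mathcal B'}$ are $A\ltimes U$-modules. They are essentially supported on $\{B\}$. Again by 3.6 b), the map $M_R\to Q_{R'}$ factors through $H_0(I;M_R)$ for large $R'$. So $(Q_R)$ is essentially supported on $\mathcal B''$ as well.

Since
$$\prod_{B''}\mathfrak a_{B+B''}\subset\mathfrak a_B+\prod_{B''}\mathfrak a_{B''},$$
the system $(Q_R)$ is essentially supported on $\{B+B'':B''\in\mathcal B''\}$. These subgroups replace $B$. ∎

By 3.3 and 1.2, the group $\Gamma$ is of type $FP_n$.

### Simple connectivity

**4.6 Proposition.** *If $n\ge2$, then $\Gamma$ is finitely presented.*

*Proof.* The transition maps are surjective, so by 4.5 the complex $X_K$ is connected for every large box $K$. Fix such a box and put $\Pi=\pi_1(X_K)$. We show that the image $\Pi'$ of $\Pi$ in $\pi_1(X_{K'})$ is trivial for $K'=z^{-R}K$ with $R$ large.

Since $\Gamma$ is of type $FP_2$, the module $H_1(X_K;\mathbb Z)$ is generated over $\Gamma$ by finitely many loops. These loops die for large $R$, and then $\Pi'$ is perfect.

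*Step 1: amalgams.* Let $\widetilde U_K$ be the colimit of the groups $K_c$ over the cells of $E$. As $E$ is a simply connected strict fundamental domain, $\Pi$ is the kernel of $\widetilde U_K\to U$ [BH, Chapter II.12].

An axis element $y$ lies in $K_c$ for a convex set of cells. If this set is non-empty, $y$ thus has a well-defined lift $\tilde y\in\widetilde U_K$. These lifts generate $\widetilde U_K$.

Let $L$ be a line spanned by a form of $U$, and put $I=I_{A_L}$. Let $\widetilde I_K$ be generated by the lifts of the axis elements whose forms are not in $L$. All these elements have lifts. Hence $\widetilde I_K$ maps onto $\widetilde I_{K'}$.

The group $\widetilde I_K$ is normal. To see this, let $y$ be one of its generating axis elements, and let $w\in K_c$ be an axis element with form in $L$. Choose $a\in A_L$ as in 3.6 with $y\in U^+$. For large $m$, both $y$ and $w$ lie in $K_{c+ma}$. The conjugates $w^{\pm1}yw^{\mp1}$ lie in $U^+\cap K_{c+ma}$, and this group is generated by axis elements with forms outside $L$.

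*Step 2: $\Pi'\subset\widetilde I_{K'}$ for large $R$.* Choose a family $K''\supset K$ with standard image in $U/I$. By 4.1, the colimit of the images of the $K''_c$ is $U/I$. So the kernel of $\widetilde U_{K''}\to U$ lies in the normal closure of the groups $I\cap K''_c$.

For large $R$ we have $K''\subset K'$. By the chain condition, we may also assume that each $I\cap K''_c$ lies in the group generated by those axis elements of $K'_c$ whose forms are not in $L$. This proves the claim. We choose $R$ so that it holds for all of the finitely many lines $L$.

*Step 3: a central element.* Let $\Pi_0\le\Pi$ be the preimage of the center of $\Pi'$. It is normal in $A\ltimes\widetilde U_K$. Suppose that $\Pi_0\ne\Pi$, and call a loop *negligible* if its conjugacy class lies in $\Pi_0$.

Consider the first step of the filtration 3.4 that contains a non-negligible loop, and let $Y$ be the union of the earlier steps. By 1.1, the family $J$ of this step is balanced and spans a line $L$, since in all other cases no new loops arise. So the attached polyhedra are strips $[0,1]\times L^\perp$. We may assume that the loop alternates between arcs that cross strips and paths in $Y$.

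An element $a\in A_L$ translates each strip along $L^\perp$. So each crossing arc and its translate bound a rectangle whose other two sides lie in $Y$. Hence the loop and its translate differ by conjugates of loops in $Y$, and these are negligible. Base the loop in a strip $uP_u$ and move it by $u^{-1}$, which commutes with $A_L$. We obtain an element $g\in\Pi\setminus\Pi_0$ that is fixed by $A_L$ modulo $\Pi_0$.

A sufficiently small axis element fixes the base point and a loop representing $g$, so its lift commutes with $g$. Every axis element with form outside $L$ is made arbitrarily small by $A_L$. Hence $\widetilde I_K$ centralizes $g$ modulo $\Pi_0$. By Steps 1 and 2, the element $g$ is then central in $\Pi/\Pi_0$.

But a perfect group modulo its center has trivial center (Grün's lemma). So $\Pi_0=\Pi$. Thus $\Pi'$ is abelian and perfect, hence trivial. Now apply 1.2. ∎

**Proof of Theorem A.** The implication a) ⇒ b) is clear. For b) ⇒ c), note that $H_t(N)=H_t(\Gamma;\mathbb F_p[\Lambda])$ and that $\mathbb F_p[\Lambda]$ is noetherian. The implication c) ⇒ d) is 2.9.

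If d) holds, then $\Gamma$ is of type $FP_n$ by 4.5, and it is finitely presented for $n\geq 2$ by 4.6. Together these give a). ∎

## 5 Proof of Theorem B

Let $\mathbf G$ be a split reductive group of semisimple rank $r$, with Borel subgroup $\mathbf B=\mathbf T\ltimes\mathbf U$. The sum of the positive coroots serves as $\delta$, and we use root coordinates on $\mathbf U$.

Let $\Delta$ be the spherical building of $\mathbf G(k)$, and let $C$ be the chamber fixed by $\mathbf B$. Let $\Delta^0$ be the union of the closed chambers opposite $C$. These complexes were studied by Abramenko [Abr]. Over an infinite field, a general position argument gives their connectivity.

**5.1 Lemma.** *The complex $\Delta^0$ is $(r-2)$-connected.*

*Proof.* Let $C_1,\dots,C_m$ be opposite $C$, say $C_i=g_i\mathbf B$. The apartments through $C_i$ consist of the chambers $g_iuw\mathbf B$, where $u\in\mathbf U$ is fixed and $w$ runs through the Weyl group.

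For fixed $w$, being opposite $C$ is an open condition on $u$. It is non-empty, because the closure of $g_i\mathbf Uw\mathbf B$ contains $C_i$. So for every chamber $C'$ in a dense open subset of $\mathbf G/\mathbf B$, the chambers $C'$ and $C_i$ are opposite for all $i$, and they span apartments that lie in $\Delta^0$. This subset has $k$-points, since $k$ is infinite.

If we remove the open chambers $C_i$ from the union of these apartments, the rest contracts along geodesics to the barycenter of $C'$. So the union is a wedge of $(r-1)$-spheres up to homotopy. Hence every finite subcomplex of $\Delta^0$ lies in an $(r-2)$-connected one. ∎

**5.2 Lemma.** *Every simple root lies in $W_1$. Every element of $W_t$ is a non-negative combination of at most $t$ simple roots.*

*Proof.* The first claim holds because each simple root group is a quotient of $\mathbf U$. The second is clear for $t\ge r$. For $t<r$ we use induction on $r$.

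The group $\mathbf U(k)$ acts on $\Delta^0$ with a closed chamber as strict fundamental domain, and $\mathbf T(k)$ fixes this chamber. The stabilizers of its faces are the groups $\mathbf U'(k)$, where $\mathbf U'$ is the intersection of $\mathbf U$ with a proper standard Levi subgroup.

By 5.1, the equivariant homology of $\Delta^0$ maps onto $H_t(\mathbf U(k))$. So this module has a finite filtration by subquotients of sums of modules $H_{t'}(\mathbf U'(k))$ with $t'\le t$. By 2.4, each weight in $W_t$ lies in some $W_{t'}(\mathbf U'(k))$, and the induction hypothesis applies. ∎

A group $\Gamma$ as in Theorem B equals $\Lambda\ltimes\mathbf U(\mathcal O_S)$ with $\Lambda=\Gamma\cap\mathbf T(\mathcal O_S)$. By 5.2, condition $(T_n)$ fails exactly if zero is a non-trivial non-negative combination of at most $n$ of the forms $\alpha_v$ with $\alpha$ simple. So Theorem B follows from Theorem A. ∎

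## References

- [Ab] H. Abels, *Finite presentability of S-arithmetic groups. Compact presentability of solvable groups*, Lecture Notes in Math. 1261, Springer, 1987.
- [Åb] H. Åberg, Bieri–Strebel valuations (of finite rank), *Proc. London Math. Soc.* 52 (1986).
- [Abr] P. Abramenko, *Twin buildings and applications to S-arithmetic groups*, Lecture Notes in Math. 1641, Springer, 1996.
- [BG] R. Bieri, J. R. J. Groves, Metabelian groups of type $(FP)_\infty$ are virtually of type $(FP)$, *Proc. London Math. Soc.* 45 (1982).
- [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- [Br1] K. S. Brown, *Cohomology of groups*, Springer, 1982.
- [Br2] K. S. Brown, Finiteness properties of groups, *J. Pure Appl. Algebra* 44 (1987).
- [Bu1] K.-U. Bux, Finiteness properties of certain metabelian arithmetic groups in the function field case, *Proc. London Math. Soc.* 75 (1997).
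- [Bu2] K.-U. Bux, Finiteness properties of soluble arithmetic groups over global function fields, *Geom. Topol.* 8 (2004).
- [BKW] K.-U. Bux, R. Köhl, S. Witzel, Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem, *Ann. of Math.* 177 (2013).
- [BW] K.-U. Bux, K. Wortman, Connectivity properties of horospheres in Euclidean buildings and applications to finiteness properties of discrete groups, *Invent. Math.* 185 (2011).
- [CGP] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive groups*, 2nd ed., Cambridge University Press, 2015.
- [CPSK] E. Cline, B. Parshall, L. Scott, W. van der Kallen, Rational and generic cohomology, *Invent. Math.* 39 (1977).
- [CT] Y. Cornulier, R. Tessera, Geometric presentations of Lie groups and their Dehn functions, *Publ. Math. IHÉS* 125 (2017).
- [Ko] D. Kochloukova, The $FP_m$-conjecture for a class of metabelian groups, *J. Algebra* 184 (1996).
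- [Sche] E. Schesler, The $\Sigma$-invariants of $S$-arithmetic subgroups of Borel groups, arXiv:2203.10132.
- [Schu] B. Schulz, Spherical subcomplexes of spherical buildings, *Geom. Topol.* 17 (2013).
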